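\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\br}{\overline{\rho}}
\renewcommand{\div}{{\rm div}\,}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Well-posedness of the Korteweg system in the two-dimensional energy space and in $bmo^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the isothermal Navier-Stokes-Korteweg system with general smooth viscosities, capillarity and pressure, constant coefficients included. In dimension two, Danchin and Desjardins obtained global weak solutions of small energy under the assumption that the density stays bounded from above and from below for all times. We prove that it is enough to assume this at the initial time. The solution is then unique, smooth for positive times, and converges to the equilibrium. The proof rests on a theorem of Koch-Tataru type, valid in any dimension $d\geq2$ and for densities of large oscillation. An explicit stationary solution shows that smoothness and convergence can fail when the initial density vanishes.
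\end{abstract}

\section{Introduction}

\subsection{Presentation of the model}

In the theory of van der Waals and Korteweg, in the form given to it by Dunn and Serrin \cite{DS}, a liquid and its vapour are described by a single density $\rho$, and the energy of the interfaces is carried by $\n\rho$. At constant temperature, the density and the velocity $u$ obey, in $\R^d$ with $d\geq2$,
$$
\begin{cases}
\p_t\rho+\div(\rho u)=0,\\
\p_t(\rho u)+\div(\rho u\otimes u)-\div S+\n P(\rho)=\rho\n\big(\kappa(\rho)\Delta\rho+\frac12\kappa'(\rho)|\n\rho|^2\big),
\end{cases}
\leqno{(NSK)}
$$
where $S=\mu(\rho)(\n u+{}^t\n u)+\lambda(\rho)\div u\,{\rm Id}$. Throughout the paper $\mu,\lambda,\kappa,P$ are smooth functions on an open interval $I\subset]0,\infty[$, and
$$
\mu>0,\qquad 2\mu+d\lambda\geq0,\qquad \kappa>0 .
$$
We assume no other relation between the coefficients. The pressure need not be monotone, so that the van der Waals law is allowed. For weak solutions the capillary force is understood in the conservative form
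\begin{equation}
\n\div(\rho\kappa\n\rho)-\tfrac12\n\big((\rho\kappa)'|\n\rho|^2\big)-\div(\kappa\n\rho\otimes\n\rho).
\label{cons}
\end{equation}
Given a reference state $\br\in I$, define $\Pi$ by $\rho\Pi''=P'$ and $\Pi(\br)=\Pi'(\br)=0$. Smooth decaying solutions satisfy
\begin{equation}
\cE(t)+\int_0^t\!\!\int S:\n u=\cE(0),\qquad
\cE=\int\Big(\frac12\rho|u|^2+\frac12\kappa(\rho)|\n\rho|^2+\Pi(\rho)\Big)dx.
\label{energy}
\end{equation}
Apart from the pressure term, the system is invariant under $(\rho,u)\mapsto(\rho,\ell u)(\ell^2t,\ell x)$. When $d=2$ this scaling preserves $\|(\n\rho,u)\|_{L^2}$, and one hopes for a theory in the energy space, as for incompressible fluids. The obstacle is that $H^1(\R^2)$ is not contained in $L^\infty$. However small it is, the energy gives no pointwise bound on the density, and hence none on the coefficients of the system.

\subsection{Known results}

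\subsubsection*{Weak solutions of small energy in dimension two}

Danchin and Desjardins \cite{DD} obtained global weak solutions near a stable equilibrium, conditionally on an upper and a lower control of the density for all times. Haspot \cite{H1} showed that for constant $\kappa$ the lower control is enough. He also removed the condition for some capillarities that are singular at vacuum, such as $\kappa=\rho^{-2}$. To our knowledge, for constant coefficients no unconditional existence result was available in the energy space, even for small data.

\subsubsection*{Large data}

The known results in several dimensions rely on the Bresch-Desjardins entropy, which requires a special dependence of the viscosities on $\rho$. We refer to \cite{BDL,AS,JP} for weak solutions, and to \cite{HMZ,GHMZ} for global strong solutions when $\kappa$ is also tied to the viscosity. For constant coefficients one has only generalized solutions, which allow for a defect in the momentum equation (see \cite{EG}).

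\subsubsection*{Strong solutions in critical spaces}

After the work of Hattori and Li \cite{HL} in Sobolev spaces of high index, well-posedness was proved in $\dot B^{d/2}_{2,1}\times\dot B^{d/2-1}_{2,1}$ in \cite{DD}; see \cite{CDX,CK} for extensions. There the density is controlled through an embedding in the bounded continuous functions. When the viscosities are proportional to $\rho$ and $\kappa$ is proportional to $1/\rho$, the system becomes semilinear, and Haspot reached larger spaces \cite{H2,H3}. In particular he proved in \cite{H3} the analogue of the Koch-Tataru theorem \cite{KT} for $\mu=\mu_0\rho$, $\lambda=0$ and $\kappa=\kappa_0/\rho$ with $\kappa_0\leq\mu_0^2$. In general, and notably for constant coefficients, the system is quasilinear. Koch and Lamm \cite{KL} adapted the method of \cite{KT} to quasilinear geometric flows whose coefficients are uniformly close to constants. A density of small energy need not have this property.

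\subsection{Notations and main results}

We set $m=\rho u$, $U=(\n\rho,m)$ and $\cC(x,r)=]0,r^2[\times B(x,r)$. A function is called \emph{regular} on $]0,T]$ if it is smooth on $]0,T]\times\R^d$ and bounded, with all its derivatives, on $[\tau,T]\times\R^d$ for each $\tau>0$. We use the norms of \cite{KT}.

\begin{defi}
For $T>0$ we set $[V]_k=\sup_{0<t\leq T}t^{\frac{k+1}2}\|\n^kV(t)\|_{L^\infty}$ and
$$
\|V\|_{C_T}=\sup_{x\in\R^d,\ r^2\leq T}r^{-\frac d2}\|V\|_{L^2(\cC(x,r))},\qquad
\|V\|_{X_T}=[V]_0+\|V\|_{C_T}.
$$
The $bmo^{-1}_T$ norm of $U_0\in\cS'$ is $N_T(U_0)=\|e^{t\Delta}U_0\|_{X_T}$.
\end{defi}

The heat kernel bounds give $N_T(U_0)\leq C\sqrt T\|U_0\|_{L^\infty}$. When $d=2$ we have $\|V\|_{C_T}\leq C\|V\|_{L^4(]0,T[\times\R^2)}$. Together with the Ladyzhenskaya inequality $\|f\|_{L^4}^2\leq C\|f\|_{L^2}\|\n f\|_{L^2}$, this yields
\begin{equation}
N_T(U_0)\leq C\|U_0\|_{L^2},\qquad N_T(U_0)\leq CT^{\frac14}\|U_0\|_{L^4}\qquad(d=2).
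\label{emb}
\end{equation}
By density, $N_T$ tends to $0$ with $T$, uniformly on compact subsets of $L^2(\R^2)$.

We begin with a local result in any dimension.

\begin{thm}
Let $J=[a,b]\subset I$. There exist $\ee_0,\delta_0,T_0\in]0,1]$, a compact interval $J'\subset I$ and constants $C_k$, depending only on $d$, $J$ and the coefficients, with the following property. Let $T\leq T_0$, let $\rho_0$ be measurable with values in $J$, let $m_0\in\cS'$, and assume that $U_0=(\n\rho_0,m_0)$ satisfies $N=N_T(U_0)\leq\ee_0$. Then $(NSK)$ has exactly one regular solution on $]0,T]$ such that $\|U\|_{X_T}\leq\delta_0$ and $(\rho,m)(t)\to(\rho_0,m_0)$ in $\cS'$ as $t\to0$. Its density has values in $J'$, and
$$
\|U\|_{X_T}\leq C_0N,\qquad [U]_k\leq C_kN\quad(k\geq1),\qquad a-C_0N\leq\rho\leq b+C_0N .
$$
\label{th1}
\end{thm}

\begin{rem}
There is no restriction on $b-a$. The theorem covers densities with small jumps. It also covers all data with $\rho_0$ valued in $J$ and $N_T(U_0)\to0$, for example $U_0\in L^d$ or $U_0\in\dot B^{d/p-1}_{p,q}$ with $p,q<\infty$.
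\end{rem}

\begin{defi}
For $d=2$, $E_T$ is the set of pairs $(\rho,u)$ such that $\rho$ has its values in a compact subset of $I$ and
$$
(\rho-\br,u)\in L^\infty(0,T;H^1\times L^2)\cap L^2(0,T;H^2\times H^1).
$$
\end{defi}

\begin{thm}
Let $d=2$ and $(\rho_0-\br,u_0)\in H^1\times L^2$, with $\rho_0$ valued in a compact subset of $I$. There exist $T^*\in]0,\infty]$ and a solution of $(NSK)$ with these data which, for every $T<T^*$, belongs to $E_T$ and is the only weak solution in $E_T$. It is regular for $t>0$, it satisfies (\ref{energy}), and $(\rho-\br,u)\in C([0,T^*[;H^1\times L^2)$. If $T^*<\infty$, then no compact subset of $I$ contains all the values of $\rho$.
\label{th2}
\end{thm}

Our main result removes the conditional assumption of \cite{DD}.

\begin{thm}
Let $J=[a,b]\subset I$, $a<\br<b$ and $P'(\br)>0$. There exist $\eta,C>0$ such that the following holds whenever
$$
a\leq\rho_0\leq b\qquad\mbox{and}\qquad y_0=\|\rho_0-\br\|_{H^1}+\|u_0\|_{L^2}\leq\eta .
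$$
\begin{enumerate}
\item If $d=2$, the solution of Theorem \ref{th2} is global. It satisfies $a-Cy_0\leq\rho\leq b+Cy_0$, and $\|(\rho-\br,\n\rho,u)(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\item If $d\geq3$ and $N_{T_0}(U_0)\leq\ee_0$, the solution of Theorem \ref{th1} extends to a global regular solution satisfying (\ref{energy}).
\end{enumerate}
\label{th3}
\end{thm}

\begin{rem}
Points have zero capacity in $\R^2$, so $\rho_0$ may take all the values of $J$, including those of the spinodal region and of the other phase. The state $\br$ may be only metastable.
\end{rem}

The positivity of $a$ plays an essential role.

\begin{prop}
Let $d=2$, $\kappa=\br=1$, $P(\rho)=\rho^2/2$, and let $\mu,\lambda$ be constant. For small $\ell>0$ there is a stationary weak solution $(\rho_\ell,0)$ of $(NSK)$ such that $0\leq\rho_\ell\leq1$ and $\rho_\ell\notin C^1$. As $\ell\to0$ we have $\|\rho_\ell-1\|_{H^1}\to0$, while $\|\n\rho_\ell\|_{L^p(B(0,1))}\to\infty$ for every $p>2$.
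\label{stat}
\end{prop}

Thus, for weak solutions with vacuum, the energy alone yields no gain of regularity on the density. We do not settle global existence for large data, nor for initial densities that vanish or are unbounded.

The paper is organized as follows. In Section 2 we estimate a linear system whose coefficients are given by the density. We freeze these coefficients at each point and each scale; the error is not uniformly small, but it is small against any Carleson measure. Sections 3, 4 and 5 contain the proofs of the three theorems. Proposition \ref{stat} is proved in the appendix.

\section{A priori estimates}

Repeated indices are summed. For $U=(g,m)\in\R^d\times\R^d$, define the matrices $A^{jk}(\rho)$ by
$$
\p_j\p_k\big(A^{jk}(\rho)U\big)=
\begin{pmatrix}
\Delta g-\n\div(g+m)\\[1mm]
\Delta\big(\frac\mu\rho m\big)+\n\div\big(\frac{\mu+\lambda}\rho m+\rho\kappa g\big)
\end{pmatrix}.
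$$
If $g=\n\rho$ then $\Delta g=\n\div g$. By (\ref{cons}), the gradient of the mass equation and the momentum equation therefore read
$$
\p_tU=\p_j\p_k\big(A^{jk}(\rho)U\big)+\p_jQ^j(\rho,U)+B(\rho)U.
\leqno{(K)}
$$
Here $B(\rho)U=(0,-P'(\rho)g)$. The first component of $Q$ is zero, and the second one is the quadratic form in $U$ given, with $u=m/\rho$, by
$$
-m\otimes u-\mu'(g\otimes u+u\otimes g)-\kappa\,g\otimes g-\big(\lambda'g\cdot u+\tfrac12(\rho\kappa)'|g|^2\big){\rm Id}.
$$

We say that a regular pair $(\rho,m)$ is \emph{admissible of size $\delta$} if $\p_t\rho+\div m=0$, if $\rho(t)$ tends in $\cS'$ to some $\rho_0\in L^\infty$ as $t\to0$, and if $\|(\n\rho,m)\|_{X_T}\leq\delta$. In this section a compact interval $J'\subset I$ is fixed, $T\leq1$, and the constants do not depend on $T$. We study the linear system
$$
\p_tV=\p_j\p_k\big(A^{jk}(\rho)V+G^{jk}\big)+\p_jF^j+H,
\leqno{(L)}
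$$
whose regular source terms are measured by
$$
Y=\|G\|_{X_T}+[G]_1+\sup_{t\leq T}t\|F(t)\|_{L^\infty}+\sup_{x,\ r^2\leq T}r^{-d}\|F\|_{L^1(\cC(x,r))}+T[H]_0 .
$$

\begin{prop}
There exist $\delta_1,C>0$ with the following property. Let $(\rho,m)$ be admissible of size $\delta\leq\delta_1$, with $\rho$ valued in $J'$. If $V\in X_T$ is a regular solution of $(L)$ and $V(t)\to0$ in $\cS'$ as $t\to0$, then $\|V\|_{X_T}\leq CY$.
\label{lin}
\end{prop}

\subsection{Preliminary results}

The first lemma uses only the mass equation. A bound of the same kind as (\ref{da}) appears in \cite{H3}. Fix a radial $\chi\in C_c^\infty(B(0,1))$, nonnegative and of integral $1$, and set $\chi_h=h^{-d}\chi(\cdot/h)$.

\begin{lem}
Let $(\rho,m)$ be admissible of size $\delta$. For $0<s\leq t\leq T$, $r^2\leq T$ and any $V$,
\begin{gather}
\|\rho(t)-\chi_{\sqrt t}*\rho_0\|_{L^\infty}\leq C\delta,\label{da}\\
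|\rho(s,y)-\rho(t,x)|\leq C\delta\Big(\frac{|x-y|+\sqrt{t-s}}{\sqrt t}+\log\frac ts\Big),\label{db}\\
\|(\rho-\rho(r^2,x))V\|_{L^2(\cC(x,r))}\leq C\delta\,r^{\frac d2}\|V\|_{C_T}.\label{dc}
\end{gather}
In (\ref{da}) and (\ref{db}) one may replace $\delta$ by $[(\n\rho,m)]_0$.
\label{dens}
\end{lem}

\noindent\textbf{Proof:} For $h>0$ and $1\leq p\leq\infty$ we have
\begin{equation}
\|\rho(t)-\chi_h*\rho(t)\|_{L^p}\leq h\|\n\rho(t)\|_{L^p},\qquad
\|\chi_h*(\rho(t)-\rho(s))\|_{L^p}\leq\frac Ch\int_s^t\|m\|_{L^p}.
\label{moll}
\end{equation}
Take $p=\infty$. The choice $h=\sqrt t$, $s\to0$ gives (\ref{da}). For $s\geq t/2$, the choice $h=\sqrt{t-s}$ gives $\|\rho(t)-\rho(s)\|_{L^\infty}\leq C\delta\sqrt{(t-s)/t}$. For $s<t/2$ we add these bounds over dyadic time intervals. Since $|\n\rho(t)|\leq\delta/\sqrt t$, (\ref{db}) follows.

Now set $c=\rho(r^2,x)$. Let $0\leq\varphi\leq1$ be supported in $B(x,3r)$ and equal to $1$ on $B(x,2r)$, with $|\n\varphi|\leq C/r$. Then
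$$
\frac d{dt}\int\varphi(\rho-c)^2=2\int\varphi\,m\cdot\n\rho+2\int(\rho-c)\,m\cdot\n\varphi .
$$
Both terms on the right have a norm at most $C\delta^2r^d$ in $L^1(0,r^2)$. For the first one we use the $C_T$ norm, and for the second one (\ref{db}) and $|m|\leq\delta/\sqrt t$. At $t=r^2$ the integral on the left is at most $C\delta^2r^d$. Letting $t\to0$, we see that $f=(\rho_0-c){\bf 1}_{B(x,2r)}$ satisfies $\|f\|_{L^2}\leq C\delta r^{d/2}$.

By (\ref{da}), $|\rho-c|\leq|\chi_{\sqrt t}*f|+C\delta$ on $\cC(x,r)$. Carleson's embedding theorem (\cite{St}, Chapter II, Section 2) states that
$$
\int_0^T\!\!\int|\chi_{\sqrt t}*f|^2|V|^2\,dy\,dt\leq C\|V\|_{C_T}^2\|f\|_{L^2}^2,
$$
and this proves (\ref{dc}). $\blacksquare$

\medskip
We next consider a constant $\varrho\in J'$. On the components of $(g,m)$ orthogonal to $\xi$, and on those parallel to $\xi$, the symbol $A(\varrho,\xi)=A^{jk}(\varrho)\xi_j\xi_k$ acts respectively as
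$$
|\xi|^2\begin{pmatrix}1&0\\0&\mu/\varrho\end{pmatrix}\qquad\mbox{and}\qquad
|\xi|^2\begin{pmatrix}0&-1\\ \varrho\kappa&(2\mu+\lambda)/\varrho\end{pmatrix}.
$$
Both matrices have positive trace and determinant. So the system is parabolic in the sense of Petrovskii, and $|e^{-tA(\varrho,\xi)}|\leq Ce^{-ct|\xi|^2}$. As the symbol is a polynomial, $e^{-A(\varrho,\cdot)}$ is bounded in $\cS$ for $\varrho\in J'$. The fundamental solution $\Gamma_\varrho$ thus satisfies, for $n\leq2$,
\begin{equation}
\Big(1+\frac{|x|}{\sqrt t}\Big)|\n^n\Gamma_\varrho(t,x)|\leq Ct^{-\frac n2}\Phi_t(x),\qquad
\Phi_t(x)=t^{-\frac d2}\Big(1+\frac{|x|}{\sqrt t}\Big)^{-d-2}.
\label{ker}
\end{equation}

\begin{lem}
Let $\cT_\varrho M(t)=\p_j\p_k\int_0^t\Gamma_\varrho(t-s)*M^{jk}(s)\,ds$ and $x_n=x+rn/\sqrt d$. Then
$$
\|\cT_\varrho M\|_{L^2(\cC(x,r))}\leq C\sum_{n\in\Z^d}(1+|n|)^{-d-2}\|M\|_{L^2(\cC(x_n,r))}.
$$
\label{off}
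\end{lem}

\noindent\textbf{Proof:} Split $M$ along the cubes of side $r/\sqrt d$ centred at the points $x_n$. Plancherel's theorem in $x$ and Young's inequality in $t$ show that $\cT_\varrho$ is bounded on $L^2(\R_+\times\R^d)$. This settles the terms $|n|\leq4\sqrt d$. The other cubes lie at distance at least $cr|n|$ from $B(x,r)$. There $|\n^2\Gamma_\varrho|\leq C(r|n|)^{-d-2}$ by (\ref{ker}), and the Cauchy-Schwarz inequality concludes. $\blacksquare$

\subsection{Proof of the proposition}

For any $\varrho\in J'$, set $Z^{jk}=(A^{jk}(\rho)-A^{jk}(\varrho))V$. We write Duhamel's formula from a time $\tau>0$ and let $\tau\to0$:
\begin{equation}
V(t)=\int_0^t\Gamma_\varrho(t-s)*\big(\p_j\p_k(Z^{jk}+G^{jk})+\p_jF^j+H\big)(s)\,ds .
\label{duh}
\end{equation}

\noindent\textbf{The pointwise bound.} Fix $(t,x)$ and choose $\varrho=\rho(t,x)$. By (\ref{db}) and (\ref{ker}), the contribution of $Z$ to $V(t,x)$ is at most
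$$
C\delta[V]_0\int_0^t\frac1{(t-s)\sqrt s}\Big(\sqrt{\frac{t-s}t}+\log\frac ts\Big)ds\leq\frac{C\delta}{\sqrt t}[V]_0 .
$$
For $s\geq t/2$ we put one derivative on the kernel and use $|\n G|+|F|\leq CY/t$. For $s\leq t/2$ we put all the derivatives on the kernel. We then use $|G|\leq Y/\sqrt s$, and the $L^1$ bound on $F$ along a covering of $\R^d$ by balls of radius $\sqrt t$. Each of these terms is at most $CY/\sqrt t$. Finally $H$ contributes at most $CY\sqrt t/T$. Hence
\begin{equation}
[V]_0\leq C\delta[V]_0+CY.
\label{pt}
\end{equation}

\noindent\textbf{The Carleson bound.} We first treat $F$ as in \cite{KT}. Let $w^j=\int_0^te^{(t-s)\Delta}F^j\,ds$ and $V_F=\p_jw^j$. The same splitting at $s=t/2$ gives $|w|+\sqrt t|\n w|\leq CY$. Multiplying $\p_tw-\Delta w=F$ by $\varphi w$, where $\varphi$ is a smooth cut-off adapted to $B(x,r)$, we get
$$
\iint_{\cC(x,r)}|\n w|^2\leq Cr^d\|w\|_{L^\infty}^2+\|w\|_{L^\infty}\int_0^{r^2}\!\!\!\int\varphi|F|\leq CY^2r^d .
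$$
So $\|V_F\|_{X_T}\leq CY$. Let $\Lambda^{jk}$ be the identity matrix if $j=k$, and $0$ otherwise. Duhamel's formula for $V-V_F$ reads
\begin{equation}
\begin{gathered}
V=V_F+\cT_\varrho M+\int_0^t\Gamma_\varrho(t-s)*H(s)\,ds,\\
M^{jk}=Z^{jk}+G^{jk}+(A^{jk}(\varrho)-\Lambda^{jk})V_F .
\end{gathered}
\label{duh2}
\end{equation}
Fix $x$ and $r\leq\sqrt T$, and choose this time $\varrho=\rho(r^2,x)$. We have $|\rho(r^2,x_n)-\varrho|\leq\delta|n|$, so (\ref{dc}) at the point $x_n$ gives
$$
\|M\|_{L^2(\cC(x_n,r))}\leq Cr^{\frac d2}\big((1+|n|)\delta\|V\|_{C_T}+Y\big).
$$
The series $\sum(1+|n|)^{-d-1}$ converges, and the term in $H$ is bounded by $CY\sqrt t/T$. Lemma \ref{off} thus yields $\|V\|_{C_T}\leq C\delta\|V\|_{C_T}+CY$. With (\ref{pt}), this proves the proposition for $\delta_1$ small. $\blacksquare$

\subsection{Higher derivatives}

\begin{lem}
Let $(\tilde\rho,\tilde m)$ be a regular solution of the mass equation with $\tilde\rho$ valued in $J'$, and set $\tilde U=(\n\tilde\rho,\tilde m)$. Let $U$ be a regular solution of
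\begin{equation}
\p_tU=\p_j\p_l\big(A^{jl}(\tilde\rho)U\big)+\p_jQ^j(\tilde\rho,\tilde U)+B(\tilde\rho)\tilde U.
\label{it}
\end{equation}
Let $k\geq1$ and $\sigma\leq1$, and assume that $[U]_i+[\tilde U]_i\leq R\sigma$ for all $i<k$. Then $[U]_k\leq\frac13[\tilde U]_k+C_{k,R}\,\sigma$. If $U=\tilde U$, then $[U]_k\leq C_{k,R}\,\sigma$.
\label{smooth}
\end{lem}

\noindent\textbf{Proof:} Moving the origin of time to $\tau>0$ preserves the assumptions and makes all the norms finite. As we can let $\tau\to0$ in the conclusions, we assume that they are finite.

For $|\alpha|=k$, the function $W=\p^\alpha U$ solves $\p_tW=\p_j\p_l(A^{jl}(\tilde\rho)W)+\p_jF^j$. Here $F^j$ consists of $\p_l([\p^\alpha,A^{jl}(\tilde\rho)]U)$, of $\p^\alpha Q^j$, and of a derivative of order $k-1$ of $B\tilde U$. Give the weight $i+1$ to $\n^iU$ and $\n^i\tilde U$. By the Leibniz rule, the first two terms are sums of products of at least two such factors, with total weight $k+2$ and bounded coefficients. So each product has no factor of order greater than $k$, and at most one of order $k$. The last term has weight $k$. Since $T\leq1$, we get
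$$
\|F(s)\|_{L^\infty}\leq Cs^{-\frac{k+2}2}\big([U]_k+[\tilde U]_k+\sigma\big).
$$
Fix $(t,x)$ and $\theta\leq\frac12$, and write Duhamel's formula on $[(1-\theta)t,t]$ with $\varrho=\tilde\rho(t,x)$. In the initial term we put one derivative on the kernel. By (\ref{db}) and (\ref{ker}),
$$
[U]_k\leq C\theta^{-\frac12}\sigma+C\theta^{\frac12}\big([U]_k+[\tilde U]_k+\sigma\big).
$$
Both assertions follow by choosing $C\theta^{1/2}\leq\frac14$. $\blacksquare$

\section{Proof of Theorem \ref{th1}}

Fix a compact interval $J'\subset I$ containing $J$ in its interior. By (\ref{da}), if $\delta_0\leq\min(1,\delta_1)$ is small, every admissible pair of size $\delta_0$ with initial density $\rho_0$ has its density in $J'$.

We use the following classical fact (\cite{Fr}, Chapter 9, and \cite{Ei}). Consider a uniformly Petrovskii-parabolic linear system on a strip, whose coefficients, source and initial datum are smooth and bounded with all their derivatives. Then the Cauchy problem has a unique solution in the same class.

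\subsection{Existence}

\subsubsection{Step 1: The iterative scheme}

We start from the admissible pair $\rho^0=e^{t\Delta}\rho_0$, $m^0=-\n\rho^0$, and we set $U_L=e^{t\Delta}U_0$. Both $U^0$ and $U_L$ satisfy $[\,\cdot\,]_k\leq C_kN$.

Suppose that $(\rho^n,m^n)$ is admissible of size $\delta_0$, with initial density $\rho_0$ and with all $[U^n]_k$ finite. We look for a solution $U^{n+1}=U_L+V$ of (\ref{it}) with $(\tilde\rho,\tilde U)=(\rho^n,U^n)$. This means that $V$ solves $(L)$ with $\rho=\rho^n$ and
$$
G^{jk}=(A^{jk}(\rho^n)-\Lambda^{jk})U_L,\qquad F=Q(\rho^n,U^n),\qquad H=B(\rho^n)U^n .
$$
Multiply these sources by a cut-off in time which vanishes for $t\leq\tau$ and equals $1$ for $t\geq2\tau$. The classical theory gives a regular solution $V_\tau$ vanishing for $t\leq\tau$. Proposition \ref{lin} bounds $V_\tau$ in $X_T$. Lemma \ref{smooth}, applied to $U_L+V_\tau$ from the time $2\tau$, bounds its derivatives away from $t=0$. Along a sequence $\tau\to0$ we thus obtain a regular solution $V$. It tends to $0$ in $\cS'$, because for $\phi\in\cS$
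$$
|\langle V_\tau(t),\phi\rangle|\leq C_\phi\sqrt t+\int_0^t\!\!\int|F||\n\phi| .
$$
Moreover all $[U^{n+1}]_k$ are finite and, for some constant $C_*\geq2$,
\begin{equation}
\|U^{n+1}\|_{X_T}\leq C_*\big(N+\|U^n\|_{X_T}^2+T\|U^n\|_{X_T}\big).
\label{rec}
\end{equation}

Write $U^{n+1}=(g,m^{n+1})$. By the first component of (\ref{it}), ${\rm curl}\,g$ solves the heat equation with zero datum in $\cS'$, so it vanishes. Hence $\p_tg=-\n\div m^{n+1}$, and $\rho^{n+1}=\rho_0-\div\int_0^tm^{n+1}$ satisfies $\n\rho^{n+1}=g$. This function is bounded by (\ref{moll}), so $(\rho^{n+1},m^{n+1})$ is admissible.

\subsubsection{Step 2: Uniform estimates and convergence}

Choose $C_*(\delta_0+T_0)\leq\frac12$ and $2C_*\ee_0\leq\delta_0$. Then (\ref{rec}) gives $\|U^n\|_{X_T}\leq2C_*N\leq\delta_0$ for all $n$, so the scheme is well defined. Lemma \ref{smooth} and an induction on $k$ give $\sup_n[U^n]_k\leq C_kN$. In particular $[U^n]_1\leq C\delta_0$, with $C$ independent of $\delta_0$.

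For $n\geq1$, the difference $U^{n+1}-U^n$ solves $(L)$ with zero datum, $\rho=\rho^n$, and
\begin{gather*}
G=(A(\rho^n)-A(\rho^{n-1}))U^n,\qquad F=Q(\rho^n,U^n)-Q(\rho^{n-1},U^{n-1}),\\
H=B(\rho^n)U^n-B(\rho^{n-1})U^{n-1}.
\end{gather*}
Let $D_n=\|U^n-U^{n-1}\|_{X_T}$. The pair $(\rho^n-\rho^{n-1},m^n-m^{n-1})$ is admissible with zero initial density, so (\ref{da}) gives $\|\rho^n-\rho^{n-1}\|_{L^\infty}\leq CD_n$. Therefore $Y\leq C(\delta_0+T_0)D_n$. After reducing $\delta_0$, $T_0$ and $\ee_0$, Proposition \ref{lin} gives $D_{n+1}\leq\frac12D_n$.

Thus $U^n$ converges in $X_T$ and $\rho^n$ converges uniformly. This allows us to pass to the limit in the equations integrated from $t=0$ against functions of $\cS$. The limit is a regular solution with the prescribed data and bounds, the bound on $\rho$ coming from (\ref{da}).

\subsection{Uniqueness}

Let $U$ and $U'$ be two solutions of size at most $\delta_0$ with the same data. By Lemma \ref{smooth}, $[U]_1+[U']_1\leq C\delta_0$. The estimate of Step 2 then gives $\|U-U'\|_{X_T}\leq\frac12\|U-U'\|_{X_T}$, so $U=U'$, and $\rho=\rho'$ by (\ref{da}). $\blacksquare$

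\begin{rem}
By uniqueness we may apply the theorem on $]0,t]$, which gives
\begin{equation}
\sqrt t\,\|U(t)\|_{L^\infty}+\|\rho(t)-\chi_{\sqrt t}*\rho_0\|_{L^\infty}\leq CN_t(U_0).
\label{short}
\end{equation}
Also, the $X$ norm of a bounded function is small on short time intervals. So two regular solutions, with densities in a compact subset of $I$, which agree at a positive time agree afterwards.
\label{glue}
\end{rem}

\section{Proof of Theorem \ref{th2}}

\subsection{Solutions of finite energy}

The next result holds in any dimension $d\geq2$.

\begin{prop}
In Theorem \ref{th1}, assume in addition that $(\rho_0-\br,U_0)\in L^2$. Then $(\rho-\br,U)$ belongs to $C([0,T];L^2)$, and to $C(]0,T];H^k)$ for all $k$. The equality (\ref{energy}) holds, and
\begin{equation}
\|(\rho-\br,U)\|_{L^\infty(0,T;L^2)}+\|\n u\|_{L^2(0,T;L^2)}\leq C\|(\rho_0-\br,U_0)\|_{L^2}.
\label{l2}
\end{equation}
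\label{fin}
\end{prop}

\noindent\textbf{Proof:} Assume first that $U$ is bounded on $]0,T]\times\R^d$. By (\ref{moll}) we have $|\rho(s,y)-\rho(t,x)|\leq C(|x-y|+\sqrt{t-s})$. Duhamel's formula for $(K)$, with $\varrho=\rho(t,x)$, then gives
\begin{equation}
|U(t,x)-\Gamma_\varrho(t)*U_0(x)|\leq(\cK|U|)(t,x),\qquad \cK f(t)=C\int_0^t\frac{\Phi_{t-s}*f(s)}{\sqrt{t-s}}\,ds.
\label{volt}
\end{equation}
The norms of the powers of the Volterra operator $\cK$ are summable, both on $L^\infty(0,T;L^\infty)$ and on $L^\infty(0,T;L^2)$. Iterating (\ref{volt}), we get $|U|\leq C\sum_n\cK^n(\Phi_t*|U_0|)$, so $U\in L^\infty(0,T;L^2)$. Since $\int\Gamma_\varrho(t)={\rm Id}$,
$$
|\Gamma_\varrho(t)*U_0-U_0|(x)\leq C\int\Phi_t(y)|U_0(x-y)-U_0(x)|\,dy,
$$
and (\ref{volt}) shows that $U(t)\to U_0$ in $L^2$. By (\ref{moll}) with $p=2$,
\begin{equation}
\|\rho(t)-\chi_{\sqrt t}*\rho_0\|_{L^2}\leq C\sqrt t\,\|U\|_{L^\infty(0,T;L^2)}.
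\label{r2}
\end{equation}
On $[\tau,T]$, the term $F$ in the proof of Lemma \ref{smooth} satisfies $|F|\leq C\sum_{i\leq k}|\n^iU|$. With $\cK$ now starting at $\tau$, we thus have
$$
|\n^kU|\leq C(t-\tau)^{-\frac12}\Phi_{t-\tau}*|\n^{k-1}U(\tau)|+\cK\sum_{i\leq k}|\n^iU| .
$$
The same iteration and an induction on $k$ show that $U$ is locally bounded in $H^k$ on $]0,T]$. By $(K)$ it is also continuous in $H^k$.

This justifies the energy computation. With $\cE_1=\frac12\int(\rho|u|^2+\kappa|\n\rho|^2)$, it reads
\begin{equation}
\frac d{dt}\cE_1+\int S:\n u=-\int u\cdot\n P=-\frac d{dt}\int\Pi(\rho).
\label{e1}
\end{equation}
The middle term is at most $C\cE_1$, with $C$ depending only on $J'$ and the coefficients. Hence $\cE_1(t)\leq e^{Ct}\cE_1(0)$.

In the general case, consider the data $e^{\Delta/n}(\rho_0,m_0)$. Convolution with the heat kernel does not increase $N_T$ and keeps the density in $J$. By (\ref{short}), each corresponding solution $U^n$ is bounded. By the first part, the sequence $(U^n)$ is then bounded in $L^\infty(0,T;L^2)$. A subsequence converges locally, with all derivatives, to a regular solution of size at most $\delta_0$. This limit has the right data, since $|\langle(\rho^n,m^n)(t)-(\rho^n,m^n)(0),\phi\rangle|\leq C_\phi t$ uniformly in $n$. It is therefore the solution of Theorem \ref{th1}.

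By Fatou's lemma $\cE_1(t)\leq e^{Ct}\cE_1(0)$, and $\rho(t)-\rho_0\to0$ in $L^2$ by (\ref{r2}). So $(\sqrt\kappa\,\n\rho,m/\sqrt\rho)$ tends weakly in $L^2$ to its initial value, and the bound on $\cE_1$ makes this convergence strong. The first part applies on each $[\tau,T]$, and letting $\tau\to0$ gives (\ref{energy}).

Finally, let $D^\circ u$ be the trace-free part of the symmetric gradient. As $2\mu+d\lambda\geq0$, we have $S:\n u\geq2\mu|D^\circ u|^2$. Integrating by parts, $2\|D^\circ u\|_{L^2}^2=\|\n u\|_{L^2}^2+(1-\frac2d)\|\div u\|_{L^2}^2$. So (\ref{l2}) follows from (\ref{e1}) and (\ref{r2}). $\blacksquare$

\subsection{Existence}

From now on in this section $d=2$. By (\ref{emb}), $N_T(U_0)\leq\ee_0$ for $T$ small, so Theorem \ref{th1} and Proposition \ref{fin} apply. It remains to bound $\n^2\rho$ in $L^2(0,T;L^2)$. As in \cite{DD,BDL}, we test the momentum equation against a gradient of the density.

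Let $w=\int_{\br}^\rho\sqrt\kappa$. The capillary force equals $\rho\n(\sqrt\kappa\,\Delta w)$, and $\p_tw=-u\cdot\n w-\rho\sqrt\kappa\,\div u$. Hence
\begin{multline*}
\frac d{dt}\int u\cdot\n w+\int\sqrt\kappa\,|\Delta w|^2+\int\frac{P'\sqrt\kappa}\rho|\n\rho|^2\\
=\int\rho\sqrt\kappa\,(\div u)^2+\int(u\,\div u-u\cdot\n u)\cdot\n w-\int S:\n\Big(\frac{\n w}\rho\Big).
\end{multline*}
The right-hand side is bounded by
$$
C\|\n u\|_{L^2}\big(\|\n u\|_{L^2}+\|\Delta w\|_{L^2}+\|u\|_{L^4}^2+\|\n w\|_{L^4}^2\big).
$$
By the Ladyzhenskaya and Young inequalities,
\begin{equation}
\frac d{dt}\int u\cdot\n w+c\|\Delta w\|_{L^2}^2+\int\frac{P'\sqrt\kappa}\rho|\n\rho|^2\leq C\|\n u\|_{L^2}^2,
\label{cross}
\end{equation}
where $c,C>0$ depend only on the coefficients, the range of $\rho$ and $\|U\|_{L^\infty L^2}$. Integrating in time and using (\ref{l2}), we get $\n^2w\in L^2(0,T;L^2)$. Since $|\n^2\rho|\leq C(|\n^2w|+|\n w|^2)$, the solution belongs to $E_T$.

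\subsection{Uniqueness}

Let $(\rho,u)\in E_T$ be any weak solution, and let $J$ contain the range of $\rho$. Then $U\in L^4(]0,T[\times\R^2)\cap L^2(0,T;H^1)$, and $(K)$ gives $\p_tU\in L^2(0,T;H^{-1})$. Thus $(\rho-\br,U)\in C([0,T];L^2)$. By compactness there is $T_1\leq T_0$ such that $N_{T_1}(U(\tau))\leq\ee_0$ for all $\tau\in[0,T]$.

For almost every $\tau$ we have $U(\tau)\in H^1\subset L^4$. Take such a time as the origin, and let $(\rho_1,U_1)$ be the solution of Theorem \ref{th1} issued from it. We claim that $U=U_1$ as long as both are defined.

The initial density is now H\"older continuous. By (\ref{short}) and (\ref{emb}), $\rho_1$ is therefore uniformly continuous on $[0,T_1]\times\R^2$. Let $\omega(r)$ be its largest increment for $|x-y|\leq r$ and $|t-s|\leq r^2$. The difference $V=U-U_1$ solves $(L)$ with the coefficient $\rho_1$, zero datum, and
$$
G=(A(\rho)-A(\rho_1))U,\qquad F=Q(\rho,U)-Q(\rho_1,U_1),\qquad H=B(\rho)U-B(\rho_1)U_1 .
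$$
Denote by $\|\cdot\|_p$ the norm of $L^p(]0,r^2[\times\R^2)$, and take $r$ so small that $\beta=\|U\|_4+\|U_1\|_4\leq1$. We have
$$
\frac d{dt}\|\rho-\rho_1\|_{L^2}^2=2\int(m-m_1)\cdot\n(\rho-\rho_1),
$$
so the Ladyzhenskaya inequality gives $\|\rho-\rho_1\|_4\leq C\|V\|_2$. By H\"older's inequality,
$$
\|G\|_2+\|F\|_{4/3}\leq C\beta\|V\|_2,\qquad\|H\|_2\leq C\|V\|_2 .
$$
Moreover $\|V_F\|_2\leq C\|F\|_{4/3}$. This is the dual form of $\|\n\int_0^te^{(t-s)\Delta}f\,ds\|_4\leq C\|f\|_2$, which follows from the energy estimate for the heat equation.

Formula (\ref{duh2}) remains valid here, by Fourier transform. We use it on each $\cC(x,r)$ with $x\in\frac r{\sqrt2}\Z^2$, taking $\varrho=\rho_1(0,x)$. On $\cC(x_n,r)$ we have $|Z|\leq C(1+|n|)\omega(r)|V|$, and the term in $H$ is dominated by $C\int_0^t\Phi_{t-s}*|H|\,ds$. We apply Lemma \ref{off} and take the $\ell^2$ norm in $x$. The balls cover $\R^2$ with bounded overlap, so Young's inequality for series gives
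$$
\|V\|_2\leq C\big(\omega(r)+\beta+r^2\big)\|V\|_2 .
$$
Hence $V=0$ and $\rho=\rho_1$ on $[0,r^2]$ for $r$ small. The argument can be repeated with a uniform step, which proves the claim.

We return to the original time variable. The claim shows that $U$ is regular on $]0,T]$. With $T_2=\min(T_1,T/2)$, it also shows that $\|U(\tau+\cdot)\|_{X_{T_2}}\leq\delta_0$ for almost every small $\tau$. Letting $\tau\to0$ gives $\|U\|_{X_{T_2}}\leq\delta_0$, so $U$ is the solution of Theorem \ref{th1} on $]0,T_2]$. Two solutions in $E_T$ with the same data thus agree near $t=0$. By continuity in time and the same argument at later times, they agree on $[0,T]$.

\subsection{Continuation}

Let $[0,T^*[$ be the maximal interval of existence. Suppose that $T^*<\infty$ and that $\rho$ stays in a compact subset of $I$. Then (\ref{e1}), (\ref{r2}) and (\ref{cross}) show that the solution belongs to $E_{T^*}$. As seen above, $(\rho-\br,U)$ is then continuous in $L^2$ up to $T^*$. We can restart the solution at this time, which contradicts maximality. $\blacksquare$

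\section{Proof of Theorem \ref{th3}}

Choose $\alpha>0$ such that $[\br-\alpha,\br+\alpha]\subset J$, such that $P'>0$ on this interval, and such that $N_{T_0}(W)\leq\ee_0$ whenever $\|W\|_{L^\infty}\leq\alpha$. On this interval $\Pi(\rho)\geq c(\rho-\br)^2$. Let $y(t)=\|(\rho-\br,U)(t)\|_{L^2}$. For a number $y_*>0$ to be fixed, we say that a time $t_0$ is \emph{good} if
$$
\rho(t_0)\mbox{ has values in }J,\qquad N_{T_0}(U(t_0))\leq\ee_0,\qquad y(t_0)\leq y_* .
$$
The time $0$ is good if $\eta$ is small. When $d=2$, the second condition follows from (\ref{emb}).

Let $t_0$ be good. By Theorem \ref{th1} and Remark \ref{glue}, the solution extends to $t_0+T_0$. By Proposition \ref{fin}, it satisfies (\ref{energy}), and $y(t)\leq Cy_*$ on $[t_0,t_0+T_0]$. For $t\in[t_0+T_0/2,t_0+T_0]$, Theorem \ref{th1} also gives $\|\n(\rho,U)(t)\|_{L^\infty}\leq C$. The interpolation inequality
\begin{equation}
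\|f\|_{L^\infty}\leq C\|f\|_{L^2}^{\frac2{d+2}}\|\n f\|_{L^\infty}^{\frac d{d+2}}
\label{gn}
\end{equation}
then yields $\|(\rho-\br,U)(t)\|_{L^\infty}\leq Cy_*^{2/(d+2)}$. We fix $y_*$ so that this is at most $\alpha$. At these times the energy is coercive, and
$$
y(t)^2\leq C\cE(t)\leq C\cE(0)\leq Cy_0^2 .
$$
None of the constants depends on $t_0$. So, if $\eta$ is small, $t_0+T_0/2$ is good. By induction the solution is global, and $y(t)\leq Cy_0$ for all $t$.

Now let $d=2$. At each step $N_{T_0}(U(t_0))\leq Cy_0$ by (\ref{emb}), and Theorem \ref{th1} gives $a-Cy_0\leq\rho\leq b+Cy_0$. For $t\geq T_0$ we have $P'(\rho)>0$ and $\cE\geq0$. Then (\ref{energy}) and (\ref{cross}) show that $\n u$ and $\Delta w$ belong to $L^2(]T_0,\infty[\times\R^2)$. By the Ladyzhenskaya inequality, $U\in L^4(]T_0,\infty[\times\R^2)$. On this set $U$ is uniformly Lipschitz in $(t,x)$, so $\|U(t)\|_{L^\infty}\to0$. Finally (\ref{gn}) gives $\|\rho(t)-\br\|_{L^\infty}\to0$. $\blacksquare$

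\section{Appendix}

We prove Proposition \ref{stat}. The solution is a small droplet which holds open a hole in the fluid. Let $I_n$ and $K_n$ be the modified Bessel functions, let $s=K_1(\ell)/K_0(\ell)$, and set
$$
\rho_\ell(x)=s\,\frac{I_0(\ell)-I_0(|x|)}{I_1(\ell)}\quad\mbox{if }|x|\leq\ell,\qquad
\rho_\ell(x)=1-\frac{K_0(|x|)}{K_0(\ell)}\quad\mbox{if }|x|\geq\ell .
$$
This function vanishes on the circle $|x|=\ell$, where its radial derivative jumps from $-s$ to $s$. On each side $\Delta\rho_\ell-\rho_\ell$ is constant, so $\rho_\ell\n\Delta\rho_\ell=\n P(\rho_\ell)$ there.

The field $\rho_\ell\n\rho_\ell$ is Lipschitz. Hence the total stress
$$
\Big(\div(\rho_\ell\n\rho_\ell)-\frac12|\n\rho_\ell|^2-P(\rho_\ell)\Big){\rm Id}-\n\rho_\ell\otimes\n\rho_\ell
$$
is bounded and piecewise smooth. Its two traces on the circle both equal $s^2(\frac12{\rm Id}-\frac{x\otimes x}{\ell^2})$. It is therefore divergence free in $\R^2$, and $(\rho_\ell,0)$ is a weak solution.

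As $\ell\to0$ we have $\ell s\sim1/|\log\ell|$. Inside the disc $|\n\rho_\ell|=sI_1(|x|)/I_1(\ell)\leq s$, so $0\leq\rho_\ell\leq\ell s\leq1$ there for $\ell$ small. Integrating by parts outside the disc, we obtain
$$
\|\rho_\ell-1\|_{H^1}^2\leq2\pi\ell s+\pi\ell^2(s^2+1)\longrightarrow0 .
$$
On the other hand, for $p>2$, $\int_{|x|<\ell}|\n\rho_\ell|^p\geq c_p\,\ell^{2-p}(\ell s)^p\to\infty$. $\blacksquare$

\end{document}
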